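\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\rk}{{\rm rk}^+}
\newcommand{\val}{{\rm val}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Optimal exponents for communication in terms of\\
approximate nonnegative rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a Boolean matrix whose entries are approximated, up to an additive
error of $1/3$, by inner products of nonnegative vectors in $\RR^r$. We show
that the randomized communication complexity of $f$ is
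$O(r^{1/3}\log^{4/3}r)$, that its quantum communication complexity is
$O(r^{1/5}\log^{6/5}r)$, and that both exponents are best possible, even for
total functions. The optimal exponents were known to lie in $[1/5,1]$ and in
$[1/15,1/2]$, respectively. The same two exponents govern the worst-case cost
of estimating the inner product of a vector in the unit ball of an
unconditional norm on $\RR^r$ with a vector in the dual ball, whereas a general
norm may require $\Omega(\sqrt r)$ bits. As a by-product we obtain a total
function of polynomial approximate rank and linear quantum communication
complexity. We also prove a conjecture of Andoni, B{\l}asiok and Filtser on
the sparsification of vectors in symmetric norms.
\end{abstract}

\section{Introduction}

Many lower bounds in communication complexity rest on the fact that a short
protocol yields a low-dimensional representation of the function it computes.
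A private-coin protocol with $c$ bits, for example, assigns nonnegative vectors
in dimension $2^c$ to the inputs of the two players, so that the inner product
of two vectors is the probability of acceptance. It is natural to ask for a
converse: given such vectors in dimension $r$, how many bits must the players
exchange in order to estimate their inner product?

For $f:X\times Y\to\{0,1\}$, the {\em approximate nonnegative rank} $\rk(f)$ is
the least $r$ for which there are vectors $a_x,b_y\in\RR^r$ with nonnegative
coordinates so that $|\ip{a_x}{b_y}-f(x,y)|\le1/3$ for all $x,y$. Dropping the
sign condition gives the {\em approximate rank}. If no error is allowed, then
nonnegative vectors in $\RR^r$ yield a deterministic protocol with
$O(\log^2r)$ bits \cite{Ya}, \cite{LS}. Kol, Moran, Shpilka and Yehudayoff
\cite{KMSY} related $\rk(f)$ to the smooth rectangle bound and proposed an
analogue of this result for randomized protocols. Chattopadhyay, Mande and
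Sherif \cite{CMS} showed, however, that no bound polylogarithmic in $\rk(f)$
holds: the cost can be a fixed power of $\rk(f)$. This left open the value of
the power. Here we determine it, for randomized and for quantum protocols.

\subsection{Our contribution}

Let $R(f)$ and $Q(f)$ denote the randomized and the quantum communication
complexity of $f$, with error probability $1/3$. Shared random bits are allowed
in both models, and prior entanglement is not.

\begin{theo}\label{t11}
If $\rk(f)\le r$, where $r\ge2$, then
$$
R(f)=O(r^{1/3}\log^{4/3}r)\qquad\mbox{and}\qquad
Q(f)=O(r^{1/5}\log^{6/5}r).
$$
\end{theo}

Both estimates are tight up to the logarithmic factors.

\begin{theo}\label{t12}
For every large $n$ there are total Boolean functions $f$ and $g$, in which
each player has $O(n)$ input bits, with the following properties.
\begin{itemize}
\item $\rk(f)=O(n^3)$ and $R(f)=\Omega(n)$.
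\item $\rk(g)=O(n^5)$ and $Q(g)=\Omega(n)$.
\end{itemize}
\end{theo}

In particular, $g$ has polynomial approximate rank, and yet no quantum protocol
for it beats the trivial one by more than a constant factor.

\subsection{Related work}

Lovett \cite{Lo} proved that a Boolean matrix of exact rank $r$ has a
deterministic protocol with $O(\sqrt r\log r)$ bits. For approximate rank $r$,
G\'al and Syed \cite{GS} obtained the bounds $R(f)=O(r)$ and
$Q(f)=O(\sqrt r\log r)$. These are the best published upper bounds we know of
in terms of $\rk(f)$ as well.

The function of \cite{CMS} has $n$ input bits per player, approximate rank
$O(n^2)$, approximate nonnegative rank $O(n^{5/2})$ and randomized complexity
$\Omega(n^{1/2})$. Its quantum complexity is $\Omega(n^{1/6})$, as shown by
Anshu, Boddu and Touchette \cite{ABT} and by Sinha and de Wolf \cite{SW}. This
gives the lower bounds $1/5$ and $1/15$ for the exponents in
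Theorem~\ref{t11}, and $1/12$ for the quantum exponent in terms of approximate
rank. Theorem~\ref{t12} raises the last one to $1/5$. Chattopadhyay, Garg and
Sherif \cite{CGS} asked how large gaps of this kind can be, and proved a cubic
relation between approximate Fourier sparsity and the depth of randomized
parity decision trees for certain unions of subspaces.

Andoni, B{\l}asiok and Filtser \cite{ABF} studied the cost of estimating
$\ip xy$ when $x$ lies in the unit ball of a norm on $\RR^r$ and $y$ lies in
the dual ball. For symmetric norms and constant error they showed that
$O(\log r)$ bits suffice. For the operator norm on matrices one gets
essentially the vector in subspace problem \cite{Raz}, \cite{KR}, whose
complexity, in terms of the dimension $r$ of the normed space, is
$\Theta(r^{1/4})$ by the recent work of Wang \cite{Wa}.

\subsection{Techniques}

One step of our protocol resembles the work of Alon and Klartag \cite{AK} on the compression
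of inner products. They round a vector at random to a grid so coarse that the
vector itself is lost, and show that its inner products survive. We apply such
a rounding after a diagonal change of scale. It fails only on the coordinates
that are large for both players. Since {\em all} the inner products are
bounded, there are few such coordinates for every pair of inputs, and they can
be located by an extension of the halving argument of \cite{Ya}, \cite{LS}.

The lower bound also uses compression. Like the functions in \cite{CMS} and
\cite{CGS}, ours are disjoint unions of equality tests. We enforce the
disjointness by restricting a hard promise problem to a random set of inputs.
To show that it stays hard we replace any protocol by one that has a short
sketch, and count the sketches. The way the sketch is extracted follows the
sampling method of \cite{GGR}, \cite{AFKK}. Finally, the dimension is reduced
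by hashing, which serves as a nonnegative substitute for the bipartite
dimension reduction of \cite{AK}.

\section{Formal statement of the results}

A protocol {\em estimates} a number with error $\eps$ if on every input its
output is within $\eps$ of that number with probability at least $2/3$. Write
$\RR^r_+$ for the set of vectors with nonnegative coordinates.

\begin{theo}\label{t21}
Let $r\ge2$ and $r^{-1/2}\le\eps\le1$. Let $X,Y\subset\RR_+^r$ be compact sets
with $\ip xy\le1$ for all $x\in X$, $y\in Y$. If Alice holds $x\in X$ and Bob
holds $y\in Y$, then $\ip xy$ can be estimated with error $\eps$
\begin{itemize}
\item by a private-coin protocol with $O(r^{1/3}\eps^{-4/3}\log^{4/3}r)$ bits,
and
\item by a quantum protocol with $O(r^{1/5}\eps^{-4/5}\log^{6/5}r)$ qubits.
\end{itemize}
\end{theo}

Theorem~\ref{t11} follows. Indeed, multiply the vectors $a_x$ by $3/4$. All
inner products are then at most $1$, and they are at most $1/4$ when $f=0$ and
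at least $1/2$ when $f=1$, so it suffices to take $\eps=1/10$. (For $r<100$ add
zero coordinates.)

For a norm on $\RR^r$, its {\em inner product problem} is the task of
estimating $\ip xy$, where Alice holds $x$ in the unit ball and Bob holds $y$
in the dual ball. A norm is {\em unconditional} if it is invariant under
changing the signs of coordinates. Every symmetric norm is unconditional.

\begin{coro}\label{c22}
Fix $0<\eps\le1/5$. The maximum, over all unconditional norms on $\RR^r$, of
the complexity of the inner product problem with error $\eps$ is
$r^{1/3}(\log r)^{O(1)}$ for randomized protocols and $r^{1/5}(\log r)^{O(1)}$
for quantum protocols.
\end{coro}

Without the assumption on the norm the problem is strictly harder.

\begin{theo}\label{t23}
For every large $r$ there is a norm on $\RR^r$ whose inner product problem with
error $1/2$ has randomized complexity $\Omega(\sqrt r)$.
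\end{theo}

Our last result concerns protocols in which Alice sends a sparse substitute for
her vector. It is shown in \cite{ABF} that a copy of $\ell_\infty^k$ with
distortion $1/\eps$ forces every one-way protocol with error proportional to
$\eps$ to use $\Omega(k)$ bits. Conversely, for symmetric norms with no such
copy they obtain substitutes with $k^{O(\log\log k)}\log^2r$ nonzero
coordinates, and conjecture that $k^{O(1)}$ suffice. The conjecture holds, in
fact for all unconditional norms.

\begin{theo}\label{t24}
Let $0<\eps<1$, and suppose that $\ell_\infty^k$ does not embed linearly with
distortion at most $1/\eps$ in a given unconditional norm on $\RR^r$. Then for
every $x$ in the unit ball there is a random vector $\tilde x$, with at most
$\min\{\lceil48k/\eps^2\rceil,48k^3\}$ nonzero coordinates, so that for each
$y$ in the dual ball $|\ip{\tilde x}y-\ip xy|\le15\eps$ with probability at
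least $2/3$.
\end{theo}

Sections 3 and 4 contain the two parts of Theorem~\ref{t21}. Theorem~\ref{t12}
is proved in Section 5, the results on norms in Section 6, and Section 7 lists
what remains open. The letters $C,c_0,C_1,\ldots$ stand for positive absolute
constants, $\log$ is the binary logarithm, and $[r]=\{1,\ldots,r\}$.

\section{The upper bound}

The protocol has three ingredients: a change of scale, a rounding scheme for
the small coordinates, and a search for the large ones. The first is in the
spirit of Lozanovskii's factorization theorem \cite{Loz}.

\begin{lemma}\label{l31}
For $X,Y$ as in Theorem~\ref{t21} there are $\lambda_1,\ldots,\lambda_r>0$ so
that $\sum_i\lambda_ix_i\le3\sqrt r$ for all $x\in X$ and
$\sum_iy_i/\lambda_i\le3\sqrt r$ for all $y\in Y$.
\end{lemma}

\begin{proof}
Replacing $X$ and $Y$ by their convex hulls preserves the assumptions. For
$K>1$ and $\lambda\in[1/K,K]^r$ put
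$$
\Phi(\lambda;x,y)=\sum_i(\lambda_ix_i+y_i/\lambda_i).
$$
This function is convex in $\lambda$ and affine in $(x,y)$. Given $x$ and $y$,
take for $\lambda_i$ the point of $[1/K,K]$ nearest to $\sqrt{y_i/x_i}$ (any
point if $x_i=y_i=0$). Then
$\lambda_ix_i+y_i/\lambda_i\le2\sqrt{x_iy_i}+(x_i+y_i)/K$. By Cauchy--Schwarz,
$$
\min_\lambda\Phi(\lambda;x,y)\le2\sqrt{r\ip xy}+\frac{\|x\|_1+\|y\|_1}K
\le3\sqrt r
$$
for all $(x,y)\in X\times Y$, once $K$ is large enough. By the minimax theorem
a single $\lambda$ satisfies $\Phi(\lambda;x,y)\le3\sqrt r$ for all $x,y$, and
both sums in $\Phi$ are nonnegative.
\end{proof}

\begin{lemma}\label{l32}
Let $1\le m\le2r$, $\theta=1/\sqrt m$ and $0<\eps\le1$. Suppose one player
holds $z\in\RR^r_+$ with $\|z\|_1\le3\sqrt r$, the other holds
$w\in[0,\theta]^r$, and $\ip zw\le1$. Then a message of
$O(\sqrt{r/m}\,\eps^{-2}\log r)$ bits enables the second player to find
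$\ip zw$ up to $\eps/4$ with probability at least $0.9$.
\end{lemma}

\begin{proof}
Put $h=\eps^2/(400\theta)$. As in \cite{AK}, the first player rounds each $z_i$
independently to one of the two neighboring multiples of $h$, getting a value
$\tilde z_i$ with expectation $z_i$. If $p_i$ is the fractional part of
$z_i/h$, then the variance of $\tilde z_i$ is $h^2p_i(1-p_i)\le hz_i$.
Therefore the variance of $\ip{\tilde z}w$ is at most
$$
h\sum_iz_iw_i^2\le h\theta\ip zw\le\eps^2/400 ,
$$
and $|\ip{\tilde z}w-\ip zw|>\eps/4$ with probability at most $0.04$.

The message is a list in which the index $i$ appears $\tilde z_i/h$ times. Its
expected length is $\|z\|_1/h\le1200\sqrt{r/m}\,\eps^{-2}$. The player gives up
if the length exceeds $25$ times this bound, which happens with probability at
most $0.04$.
\end{proof}

For $m=1$ the next lemma is the familiar protocol for the clique versus
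independent set problem \cite{Ya}. We need the cost to be linear in $m$.

\begin{lemma}\label{l33}
Let $\cS,\cT$ be families of subsets of $[r]$ with $|S\cap T|\le m$ for all
$S\in\cS$, $T\in\cT$. If Alice holds $S\in\cS$ and Bob holds $T\in\cT$, then
both can learn $S\cap T$ by a deterministic protocol with $O(m\log^2r)$ bits.
\end{lemma}

\begin{proof}
The players maintain commonly known subfamilies $\cS'\ni S$ and $\cT'\ni T$, a
set $U\subset[r]$ and an integer $j$, with two properties: both players know
$(S\cap T)\setminus U$, and
\begin{equation}\label{e1}
|S'\cap T'\cap U|\le j\qquad\mbox{for all }S'\in\cS',\ T'\in\cT'.
\end{equation}
Initially $\cS'=\cS$, $\cT'=\cT$, $U=[r]$ and $j=m$. They stop when $j=0$ or
$U=\emptyset$, at which point $S\cap T$ is known.

At the beginning of a stage define, for each $I\subset U$ of size $j$,
$$
A_I=\bigcup_{S'\in\cS',\ I\subset S'}(S'\cap U)\setminus I,\qquad
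B_I=\bigcup_{T'\in\cT',\ I\subset T'}(T'\cap U)\setminus I .
$$
These two sets are disjoint, since a common element would violate (\ref{e1}).
Hence one of them has size at most $|U|/2$.

If Alice has a set $I\subset S$ with $|A_I|\le|U|/2$ she sends it, Bob replies
with $I\cap T$, and they replace $U$ by $A_I$. As $S\cap U\subset I\cup A_I$,
both properties are preserved. Otherwise she says that she has no such set, and
Bob acts in the same way if he has a set $I\subset T$ with $|B_I|\le|U|/2$. If
neither player has a suitable set, they delete from $\cS'$ and $\cT'$ all
members that do have one. No remaining pair has $j$ common elements in $U$,
because these would form a set $I$ suitable for one of the two. They can thus
decrease $j$ by one.

At most $1+\log r$ stages halve $U$, and each of them costs $O(m\log r)$ bits.
There are at most $m$ other stages, and each costs two bits.
\end{proof}

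\begin{proof}[Proof of the first part of Theorem~\ref{t21}]
Replace $x_i$ by $\lambda_ix_i$ and $y_i$ by $y_i/\lambda_i$, with $\lambda$
from Lemma~\ref{l31}. The inner products do not change, and now
$\|x\|_1,\|y\|_1\le3\sqrt r$ for all inputs. Let $1\le m\le2r$ be an integer,
put $\theta=1/\sqrt m$, and define
$$
S=S(x)=\{i:x_i>\theta\},\qquad T=T(y)=\{i:y_i>\theta\}.
$$
Then
\begin{equation}\label{e2}
\ip xy=\sum_{i\notin T}x_iy_i+\sum_{i\in T\setminus S}x_iy_i
+\sum_{i\in S\cap T}x_iy_i .
\end{equation}
Lemma~\ref{l32} applies to the first sum, with $z=x$ and $w=y1_{[r]\setminus
T}$, and to the second, with $z=y1_T$ and $w=x1_{[r]\setminus S}$.

Each term of the third sum exceeds $1/m$, so $|S(x)\cap T(y)|\le m$ for
{\em every} $x\in X$ and $y\in Y$. The players find $S\cap T$ by
Lemma~\ref{l33}. Alice then sends $x_i$ for each $i\in S\cap T$, with precision
$\eps/(12\sqrt r)$ and hence with $O(\log r)$ bits. This gives Bob the third
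sum up to $\eps/4$.

Finally, the three estimates are truncated to $[0,1]$ and announced, each with
precision $\eps/12$. With probability at least $0.8$ their total is within
$\eps$ of $\ip xy$. The number of bits is
$$
O\left(m\log^2r+\sqrt{r/m}\,\eps^{-2}\log r\right),
$$
and $m=\lceil r^{1/3}(\eps^2\log r)^{-2/3}\rceil$ gives the result.
\end{proof}

\section{A quantum protocol}

Only Lemma~\ref{l32} has to be changed. We use amplitude estimation
\cite[Theorem 12]{BHMT}: if a unitary procedure succeeds with probability $p$,
then $O(M)$ controlled applications of it and of its inverse, together with
reflections about the initial state and about the successful outcomes, yield
$\tilde p$ satisfying
\begin{equation}\label{e3}
|\tilde p-p|\le2\pi\sqrt p/M+\pi^2/M^2
\end{equation}
with probability at least $8/\pi^2$. Such procedures are run in a distributed
way as in \cite{BCW}.

\begin{lemma}\label{l41}
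In the setting of Lemma~\ref{l32}, the value $\ip zw$ can be found up to
$\eps/4$, with probability at least $0.9$, using
$O((r/m)^{1/4}\eps^{-1}\log r)$ qubits.
\end{lemma}

\begin{proof}
Put $\Lambda=3\theta\sqrt r$ and note that $\Lambda>1$. The first player
prepares a state on the basis vectors $|0\rangle,|1\rangle,\ldots,|r\rangle$ in
which $|i\rangle$ has amplitude $(z_i/(3\sqrt r))^{1/2}$ for $i\ge1$, the
remaining weight being on $|0\rangle$. Controlled on $i\ge1$, the second player
rotates an extra qubit so that it equals $1$ with probability $w_i/\theta$. The
procedure succeeds when this qubit is $1$, which has probability
$p=\ip zw/\Lambda\le1/\Lambda$.

A controlled application of the procedure or of its inverse is carried out by
passing these registers and one control qubit back and forth, at a cost of
$O(\log r)$ qubits. The reflections do not depend on the inputs. By
(\ref{e3}),
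$$
|\Lambda\tilde p-\ip zw|\le2\pi\sqrt\Lambda/M+\pi^2\Lambda/M^2\le\eps/4
$$
for $M=\lceil C\sqrt\Lambda/\eps\rceil$. The median of a constant number of
runs has the required reliability.
\end{proof}

Using this lemma for the first two sums in (\ref{e2}), the total cost becomes
$$
O\left(m\log^2r+(r/m)^{1/4}\eps^{-1}\log r\right).
$$
The choice $m=\lceil r^{1/5}(\eps\log r)^{-4/5}\rceil$ proves the second part
of Theorem~\ref{t21}. \hfill$\Box$

\section{The lower bound}

We treat the two kinds of protocols together. A {\em model of dimension $D$} is
a pair of nonempty compact sets $\cA,\cB\subset[-1,1]^D$ with
$0\le\ip ab\le1$ for all $a\in\cA$, $b\in\cB$. A {\em protocol in the model} is
a pair of maps $u\mapsto a(u)\in\cA$ and $v\mapsto b(v)\in\cB$, and it accepts
$(u,v)$ with probability $\ip{a(u)}{b(v)}$.

Consider protocols of cost at most $c$, with the shared random bits fixed.
Adding dummy messages, we may assume that the players alternately send one bit
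or qubit for $\ell=O(c)$ steps, the last one being the output.

In the deterministic case the coordinates are indexed by the transcripts
$\tau\in\{0,1\}^\ell$ that end with $1$. A player's behavior on one input is
described by the indicator vector of the transcripts consistent with it. Let
$\cA$ and $\cB$ consist of all the vectors that arise in this way.

In the quantum case, by \cite{Yao}, \cite{Kr}, the final state is
$\sum_{\tau\in\{0,1\}^\ell}\xi_\tau\otimes|\tau_\ell\rangle\otimes\zeta_\tau$,
where the vectors $\xi_\tau$ and $\zeta_\tau$ have norm at most $1$ and depend
only on the operations of Alice and of Bob, respectively. The acceptance
probability is $\sum\ip{\xi_\tau}{\xi_{\tau'}}\ip{\zeta_\tau}{\zeta_{\tau'}}$,
summed over $\tau,\tau'$ ending with $1$. Separating real and imaginary parts
turns this into an inner product in dimension at most $2\cdot4^\ell$. Let $\cA$
and $\cB$ be the closures of the sets of all vectors obtained.

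In both cases we get a model of dimension $2^{O(c)}$ that contains all the
protocols of cost $c$. Conversely, every protocol in the model is a limit of
actual protocols of cost $O(c)$.

Fix a model. For probability measures $\alpha,\beta$ on finite sets and a real
function $W(u,v)$, define
$$
\val(\alpha,\beta)=\max_{a(\cdot),\,b(\cdot)}\
\EE_{u\sim\alpha,\,v\sim\beta}\,W(u,v)\ip{a(u)}{b(v)} .
$$
Let $\alpha_N$ denote the empirical measure of $N$ independent samples from
$\alpha$. The point of the following lemma is that $N$ is only linear in
$\max|W|$.

\begin{lemma}\label{l51}
Suppose that $|W|\le L$, where $L\ge1$, and that
$\EE_{v\sim\beta}|W(u,v)|\le4$ for every $u$. If $N\ge CD^4L$, then
$\EE\,\val(\alpha_N,\beta)\le\val(\alpha,\beta)+0.01$.
\end{lemma}

\begin{proof}
Put $\delta=10^{-4}/D$ and $s=\lceil10^7D^2L\rceil$. Given the samples
$u_1,\ldots,u_N$, let $a_1,\ldots,a_N$ be Alice's vectors in an optimal
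protocol. Then
$$
\val(\alpha_N,\beta)=\EE_v\max_{b\in\cB}\ip{F(v)}b,\qquad\mbox{where}\quad
F(v)=\frac1N\sum_{i=1}^NW(u_i,v)a_i .
$$

We replace $F$ by a sketch. Choose $i_1,\ldots,i_s$ uniformly in $[N]$,
independently of each other and of the samples. Let $\hat a_i$ be $a_i$ with
its coordinates rounded to the nearest multiples of $\delta$, and put
$$
\hat F(v)=\frac1s\sum_{j=1}^sW(u_{i_j},v)\hat a_{i_j}.
$$
Without the rounding, each coordinate of $\hat F(v)$ would be an unbiased
estimate for that of $F(v)$, with variance at most
$\frac1{sN}\sum_iW(u_i,v)^2$. The average of this bound over $v$ is at most
$4L/s$. Hence, averaging over $v$ and the indices,
$$
\EE\|F(v)-\hat F(v)\|_1\le D\sqrt{4L/s}+4D\delta<0.002 .
$$
Let $\hat b(v)\in\cB$ maximize $\ip{\hat F(v)}b$, with ties broken by a fixed
rule. Since $\cB\subset[-1,1]^D$, the value $\ip{F(v)}{\hat b(v)}$ falls short
of $\max_b\ip{F(v)}b$ by at most $2\|F(v)-\hat F(v)\|_1$.

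For any map $v\mapsto b(v)\in\cB$ let
$$
G_b(u)=\max_{a\in\cA}\EE_v\,W(u,v)\ip a{b(v)} .
$$
Then $|G_b|\le4$ and $\EE_{u\sim\alpha}G_b(u)\le\val(\alpha,\beta)$. By the
previous paragraph,
\begin{equation}\label{e4}
\EE\,\val(\alpha_N,\beta)\le0.004+\EE\,\frac1N\sum_{i=1}^NG_{\hat b}(u_i).
\end{equation}

Now condition on the indices $i_j$ and on the samples $u_{i_j}$. The map
$\hat b$ is then determined by the $s$ rounded vectors, so it belongs to a
fixed family of at most $(3/\delta)^{Ds}$ maps. The other samples are still
independent with law $\alpha$. Hoeffding's lemma, and the usual bound on the
expected maximum of subgaussian variables, show that the last expectation in
(\ref{e4}) is at most
$$
\val(\alpha,\beta)+\frac{8s}N+4\sqrt{\frac{2Ds\ln(3/\delta)}N}.
$$
For large $C$ the two error terms add up to less than $0.006$.
\end{proof}

The next proposition removes a rare set of pairs from a hard problem while
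keeping it hard. The {\em advantage} of a protocol for two distributions
$\mu_0,\mu_1$ is its acceptance probability under $\mu_1$ minus that under
$\mu_0$.

\begin{prop}\label{p52}
Let $U$ be a finite set. Let $\mu_0,\mu_1$ be distributions on $U\times U$ with
uniform marginals, whose densities $p_0,p_1$ with respect to the uniform
measure are at most $L$, where $1\le L\le|U|$. Suppose that in a model of
dimension $D$ no protocol has advantage more than $0.1$. Let
$Z\subset U\times U$ be disjoint from both supports and contain at most a
$\gamma$ fraction of each row. Put
$$
N=\lceil CD^4L\log(2|U|)\rceil,
$$
and assume $N\gamma\le1/20$. Then there are $X,Y\subset U$, each of size at
most $N$, so that $X\times Y$ is disjoint from $Z$, and no mixture of protocols
in the model accepts with probability at least $2/3$ on all of
$(X\times Y)\cap{\rm supp}\,\mu_1$ and at most $1/3$ on all of
$(X\times Y)\cap{\rm supp}\,\mu_0$.
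\end{prop}

\begin{proof}
Let $\alpha=\beta$ be the uniform measure on $U$ and $W=p_1-p_0$. Then
$|W|\le L$, the average of $|W|$ in each row and column is at most $2$, and
$\val(\alpha,\beta)\le0.1$. Take independent uniform samples $u_1,\ldots,u_N$
and $v_1,\ldots,v_N$. By Lemma~\ref{l51},
$\EE\,\val(\alpha_N,\beta)\le0.11$.

By Chernoff's inequality, $\frac1N\sum_i|W(u_i,v)|\le4$ for all $v\in U$,
except with probability at most $|U|e^{-2N/(3L)}\le0.005/L$. When this holds we
apply Lemma~\ref{l51} again, with $\alpha_N$ fixed and the roles of the players
exchanged. Since always $|\val|\le L$, we conclude that
\begin{equation}\label{e5}
\EE\,\val(\alpha_N,\beta_N)\le0.13 .
\end{equation}

Let $Y=\{v_1,\ldots,v_N\}$. Discard every $u_i$ that forms a pair of $Z$ with
some member of $Y$, and let $X$ consist of the remaining ones. For
$e\in\{0,1\}$ put $w_e=N^{-2}\sum_{i,j}p_e(u_i,v_j)$, and let $w_e'$ be the
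part of this sum coming from discarded rows. Clearly $\EE w_e=1$. If
$p_e(u_i,v_j)>0$ then $(u_i,v_j)\notin Z$, so $u_i$ can be discarded only
because of one of the other, independent, samples $v_{j'}$. Hence
$\EE w'_e\le N\gamma$.

Suppose that a mixture of protocols as in the statement exists for every
outcome of the sampling. Extending it arbitrarily to the discarded rows gives
$$
\val(\alpha_N,\beta_N)\ge\tfrac23(w_1-w_1')-\tfrac13(w_0-w_0')-w_0' .
$$
The expectation of the right side is at least
$\frac13-\frac43N\gamma>\frac14$, contradicting (\ref{e5}).
\end{proof}

We use the known bounds for unique disjointness, in which the players hold
$S,T\subset[t]$ with $|S\cap T|\le1$ and have to decide whether the sets meet.
This requires $\Omega(t)$ bits \cite{KS}, \cite{R92} and $\Omega(\sqrt t)$
qubits \cite{R03}, also with shared randomness. (The quantum proof applies
under the promise: it approximates the acceptance probability by a polynomial
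in $|S\cap T|$, and uses only its boundedness and its values at $0$ and $1$.
See also \cite{KSW}.)

\begin{proof}[Proof of Theorem~\ref{t12}]
Put $t=n$ in the randomized case and $t=n^2$ in the quantum case, so that
unique disjointness on $[t]$ has complexity $\Omega(n)$. Consider the model
that contains the protocols of cost $c=\lfloor c_0n\rfloor$, where $c_0<1$ is
small. Its dimension satisfies $D\le2^{C_1n}$, for an integer $C_1$ independent
of $c_0$. Let $q=2^{(4C_1+1)n}$ and $U=[q]^t$. For $e\in\{0,1\}$ let $\mu_e$ be
uniform on the pairs of words that agree in exactly $e$ coordinates.

No protocol in the model has advantage more than $0.1$. To see this, start from
an instance $S,T$ of unique disjointness. Alice sets $u_i=1$ for $i\in S$ and
$u_i=2$ otherwise, and Bob sets $v_i=1$ for $i\in T$ and $v_i=3$ otherwise.
Using shared randomness, they permute the coordinates and apply an independent
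random permutation of $[q]$ in each coordinate. The resulting pair has law
$\mu_{|S\cap T|}$. A constant number of repetitions of a protocol with
advantage above $0.1$ would thus solve unique disjointness at cost $O(c)$,
which is impossible for small $c_0$.

Two independent uniform words agree in no coordinate with probability at least
$1/2$, and in exactly one with probability at least $1/(2q)$. We can therefore
take $L=2q$. Let $Z$ be the set of pairs that agree in two or more coordinates,
so that $\gamma=t^2/q^2$ will do. Then $N=2^{O(n)}$ and
$$
N\gamma=O\left(\frac{D^4t^3\log q}q\right)=O(2^{-n}t^3n)=o(1).
$$
Let $X,Y$ be given by Proposition~\ref{p52}, and for $(u,v)\in X\times Y$ let
$\phi(u,v)$ be the number of coordinates in which $u$ and $v$ agree. As
$X\times Y$ avoids $Z$, this is a total Boolean function. Its inputs can be
encoded with $O(n)$ bits, and it has no protocol of cost $c$.

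It remains to bound $\rk(\phi)$. Let $w=\lceil C\log N\rceil$, and choose
independent random functions $h_{ij}:[q]\to[10t]$ for $i\in[t]$, $j\in[w]$. The
matrix
$$
M(u,v)=\frac1w\sum_{i=1}^t\sum_{j=1}^w\sum_{l=1}^{10t}
1[h_{ij}(u_i)=l]\cdot1[h_{ij}(v_i)=l]
$$
is a matrix of inner products of nonnegative vectors in dimension $10t^2w$. For
a fixed pair, $w(M(u,v)-\phi(u,v))$ is a binomial random variable with mean at
most $w/10$. It exceeds $w/3$ with probability $e^{-\Omega(w)}<1/N^2$. Hence
for some choice of the functions
\begin{equation}\label{e6}
\phi\le M\le\phi+1/3\qquad\mbox{on }X\times Y .
\end{equation}
Thus $\rk(\phi)=O(t^2n)$, which is $O(n^3)$ for $t=n$ and $O(n^5)$ for $t=n^2$.
\end{proof}

\section{Inner products in normed spaces}

\subsection{Unconditional norms}

\begin{proof}[Proof of Corollary~\ref{c22}]
The dual of an unconditional norm is unconditional, and passing to the positive
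or the negative part of a vector does not increase such a norm. Hence $\ip xy$
is a signed sum of four inner products, to each of which Theorem~\ref{t21}
applies, with $X$ and $Y$ the nonnegative parts of the two balls. Estimating
each with error $\eps/4$, and taking medians to reduce the probability of
failure, gives the upper bounds.

For the lower bounds, choose $n$ of order $r^{1/3}$, or of order $r^{1/5}$ in
the quantum case, so that the matrix in (\ref{e6}) has the form
$M(u,v)=\ip{a_u}{b_v}$ with $a_u,b_v\in\RR_+^r$. Define
$$
\|z\|=\max\Big\{\max_{v\in Y}\sum_i|z_i|(b_v)_i,\ \eta\|z\|_\infty\Big\}.
$$
This norm is unconditional, each $b_v$ lies in the dual ball, and for small
$\eta>0$ each $\frac34a_u$ lies in the unit ball. By (\ref{e6}) their inner
product is at most $1/4$ when $\phi=0$ and at least $3/4$ when $\phi=1$. An
estimate with error $1/5$ therefore computes $\phi$, and costs $\Omega(n)$.
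\end{proof}

\subsection{General norms}

Let $\nu_\rho$ be the law of a pair $u,v\in\{-1,1\}^r$ in which the pairs
$(u_i,v_i)$ are independent, with uniform marginals and $\EE u_iv_i=\rho$. We
need an inequality of Hadar, Liu, Polyanskiy and Shayevitz \cite{HLPS}: for any
protocol with $\ell$ bits, the relative entropy, in bits, of the law of the
transcript under $\nu_\rho$ with respect to its law under $\nu_0$ is at most
$\rho^2\ell$.

\begin{proof}[Proof of Theorem~\ref{t23}]
Put $U=\{-1,1\}^r$ and $\rho=r^{-1/4}$, so that $\rho^2r=\sqrt r$. Let $\mu_1$
be $\nu_\rho$ conditioned on $|\ip uv-\rho r|\le\rho r/10$, and let $\mu_0$ be
$\nu_{-\rho}$ conditioned on $|\ip uv+\rho r|\le\rho r/10$. Both events have
probability $1-o(1)$, and by symmetry the marginals remain uniform.

Consider the model of deterministic protocols of cost
$c=\lfloor c_0\sqrt r\rfloor$. For small $c_0$ we have $D^4\le e^{0.1\sqrt r}$,
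and by the inequality above and Pinsker's inequality every advantage is at most
$0.1$. Since $\ln(1+z)\le z-z^2/2+z^3/3$, the density of $\nu_\rho$ satisfies
$$
\prod_i(1+\rho u_iv_i)\le\exp\left(\rho\ip uv-\rho^2r/2+\rho^3r/3\right),
$$
and similarly for $\nu_{-\rho}$. For large $r$ we may thus take
$L=e^{0.61\sqrt r}$, which gives $N\le e^{0.72\sqrt r}$. Let $Z$ be the set of
pairs with $|\ip uv|>\frac43\rho r$. By Hoeffding's inequality we may take
$\gamma=2e^{-8\sqrt r/9}$, and hence $N\gamma=o(1)$.

Let $X,Y$ be given by Proposition~\ref{p52}, and put $x_u=3u/(4\rho r)$. On
$X\times Y$ we have $|\ip{x_u}v|\le1$. Moreover, $\ip{x_u}v>2/3$ on the support
of $\mu_1$ and $\ip{x_u}v<-2/3$ on the support of $\mu_0$. For the norm
$\max\{\max_{v\in Y}|\ip zv|,\eta\|z\|_\infty\}$, with $\eta>0$ small, the
vectors $x_u$ lie in the unit ball and $Y$ lies in the dual ball. The sign of
an estimate with error $1/2$ separates the two supports, so such an estimate
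requires at least $c$ bits.
\end{proof}

\subsection{Sparse substitutes}

The first step below is a quantitative form of Kelley's argument on
intersection numbers \cite{Ke}.

\begin{proof}[Proof of Theorem~\ref{t24}]
If $r<k$ take $\tilde x=x$. Otherwise any $k$ normalized coordinate vectors
span a copy of $\ell_\infty^k$ with distortion at most $k$, and hence
$1/\eps<k$. It thus suffices to achieve $s=\lceil48k/\eps^2\rceil$ nonzero
coordinates.

Fix $x$ in the unit ball. There are no $k$ disjoint sets $E_j\subset[r]$ with
$\|x1_{E_j}\|>\eps$ for all $j$. Indeed, by unconditionality such sets would
satisfy
$$
\eps\max_j|c_j|\le\Big\|\sum_jc_j\,x1_{E_j}\Big\|\le\max_j|c_j|
$$
for all reals $c_j$, giving a forbidden copy of $\ell_\infty^k$.

Put $K=8k$ and $\cE=\{E\subset[r]:\|x1_E\|>2\eps\}$. We claim that some
probability measure $\pi$ on $[r]$ satisfies $\pi(E)>1/K$ for all $E\in\cE$. If
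not, the minimax theorem provides a random member of $\cE$ that contains each
coordinate with probability at most $1/K$. Take $2k$ independent copies $E_j$
of it, and let $E_j'$ be the part of $E_j$ that is not covered by the other
copies. Condition on $E_j$, and choose $y$ in the dual ball with
$\sum_{i\in E_j}|x_iy_i|=\|x1_{E_j}\|$. Each coordinate of $E_j$ is covered by
another copy with probability at most $2k/K=1/4$. By Markov's inequality, with
probability at least $1/2$ the set $E'_j$ retains at least half of this sum,
and then $\|x1_{E_j'}\|>\eps$. In some outcome this holds for $k$ of the
disjoint sets $E'_j$, a contradiction. This proves the claim.

Draw $i_1,\ldots,i_s$ independently from $\pi$, and let
$$
\tilde x=\frac1s\sum_{j=1}^s\frac{x_{i_j}}{\pi(i_j)}\,e_{i_j},
$$
where $e_1,\ldots,e_r$ is the standard basis. Fix $y$ in the dual ball and put
$E=\{i:|x_iy_i|>K\pi(i)\}$. Since $\sum_i|x_iy_i|\le1$ we have
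$\pi(E)\le1/K$. Thus $E\notin\cE$, and $\sum_{i\in E}|x_iy_i|\le2\eps$. The
expectation of $\sum_{i\in E}|\tilde x_iy_i|$ is also at most $2\eps$, so this
sum is at most $12\eps$ with probability at least $5/6$.

The sum $\sum_{i\notin E}\tilde x_iy_i$ has expectation
$\sum_{i\notin E}x_iy_i$ and variance at most
$$
\frac1s\sum_{i\notin E,\ \pi(i)>0}\frac{(x_iy_i)^2}{\pi(i)}\le\frac Ks
\le\frac{\eps^2}6 .
$$
It is therefore within $\eps$ of its expectation with probability at least
$5/6$. When both events occur the total error is at most $15\eps$.
\end{proof}

\section{Concluding remarks}

\begin{itemize}
\item
Theorems~\ref{t11} and~\ref{t12} determine the two exponents, but leave gaps of
$\log^{4/3}r$ and $\log^{6/5}r$. We do not know whether a logarithmic factor is
necessary.
\item
Nonnegativity is essential in Theorem~\ref{t21}, as Theorem~\ref{t23} shows. It
guarantees that a few large terms cannot be cancelled by the other terms of the
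inner product. We do not determine the exponents for approximate rank without
the sign condition. In particular, the hard instance in Theorem~\ref{t23} has a
promise, and it would be interesting to find a total function of approximate
rank $r$ and randomized complexity $\Omega(\sqrt r)$.
\item
The upper bounds use neither shared randomness nor entanglement. The quantum
lower bound allows the former, but our proof does not cover the latter, since
the count of sketches in Lemma~\ref{l51} requires a model of bounded dimension.
\end{itemize}

\end{document}
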